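# Rotating Black Hole Entropy from M5-branes to All Loop Orders

Claude

*Autonomous unpublished manuscript*

**Abstract.** The superconformal index of $N$ M5-branes on a hyperbolic 3-manifold reproduces the entropy function of rotating AdS$_4$ black holes, provided the higher-loop invariants of $SL(N,\mathbb C)$ Chern-Simons theory obey a large $N$ conjecture of Gang, Kim and Lee. We prove this conjecture at every loop order, for the state-integral invariants of any closed manifold with a positive spun triangulation. The remainder is of order $N$ up to logarithms, which also excludes an $N^2$ term. The proof treats the state integral as a three-dimensional lattice field theory. We find its propagator explicitly and use the pentagon identity to show that, after a rescaling of the saddle point, its bulk and surface loop corrections cancel.

## 1 Introduction

The entropy of a supersymmetric black hole in anti-de Sitter space should be visible in an index of the dual field theory. This was first shown for magnetically charged black holes in AdS$_4$ [1]. For rotating, electrically charged black holes the relevant observable is the superconformal index, and gravity predicts that its logarithm is the entropy function [2, 3]

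$$\mathcal S(\omega)=\frac{iL^2}{8G_{(4)}}\,\frac{(\omega+2\pi i)^2}{\omega}. \tag{1.1}$$

Benini, Gang and Pando Zayas [4] obtained (1.1) for the theory $\mathcal T_N[M_3]$ of $N$ M5-branes on a closed hyperbolic manifold $M_3$; see also [5]. The 3d-3d correspondence expresses the small $\omega$ expansion of the index through the $n$-loop invariants $S_n^{\rm geom}$ of $SL(N,\mathbb C)$ Chern-Simons theory. The terms $n=0,1$ are known. For all the others, [4] uses the conjecture of Gang, Kim and Lee [6]:

$$\operatorname{Im}S_2^{\rm geom}=-\frac{N^3\operatorname{vol}(M_3)}{24\pi^2}+o(N^3),\qquad \operatorname{Re}S^{\rm geom}_{2k+1},\ \operatorname{Im}S^{\rm geom}_{2k+2}=o(N^3)\quad(k\ge1). \tag{1.2}$$

The evidence for (1.2) is holographic and numerical. Later work used four-derivative supergravity to predict the terms of order $N$, which led to further conjectures on the same invariants [7]. We know of no derivation of (1.2) in Chern-Simons theory, even at two loops.

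In this paper we prove a stronger statement. Suppose that $M_3$ has a positive spun triangulation, and define the invariants by the associated state integral. Then for every $n\ge2$ there is a constant $p_n$ such that

$$\boxed{\;S_n^{\rm geom}=-\delta_{n,2}\,\frac{S_0^{\rm geom}}{4\pi^2}+O\big(N\log^{p_n}N\big)\;} \tag{1.3}$$

up to the usual real ambiguity in $S_2$. We take the 3d-3d relation as given and work order by order in $\omega$, as in [4]. The bound does not determine the higher-loop terms of order $N$ or $\log N$.

Several ingredients have precedents. The lattice is that of [8, 9]. Our propagator is a three-dimensional analogue of Kenyon's formula on isoradial graphs [10], and the sum over images follows a continuum proposal of [11]. The use of local moves is modelled on Baxter's $Z$-invariance [12], and the rigidity argument on the uniqueness of solutions to the five-term relation [13]. The closest lattice result is that of Bazhanov, Kashaev, Mangazeev and Sergeev [14]. They use functional relations for the transfer matrix to find the partition function per site of homogeneous models built from the quantum dilogarithm. Here we need control of each perturbative order on a closed manifold, including its faces and filled cusps.

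Section 2 sets up the state integral and section 3 constructs its propagator. Section 4 proves the cancellations on infinite lattices. Section 5 derives (1.3) and the large $N$ index, and we conclude in section 6. Two appendices contain the sum over images and the proof of the identity for local moves.

## 2 3d-3d relation and the state integral

### 2.1 Superconformal index

Let $q=e^{-\omega}$. As $\omega\to0$ with $\operatorname{Im}\omega<0$, the 3d-3d relation gives [4]

$$\mathcal I_{\rm sci}\simeq\frac{|\mathrm{Hom}(\pi_1M_3,\mathbb Z_N)|}{N}\,B^{\rm geom}(q)\,B^{\overline{\rm geom}}(q^{-1}),\qquad \log B^\alpha(e^\hbar)\sim\sum_{n\ge0}\hbar^{n-1}S_n^\alpha, \tag{2.1}$$

where $S_n^{\rm geom}=(S_n^{\overline{\rm geom}})^*$. The first two terms are [4, 15]

$$\operatorname{Im}S_0^{\rm geom}=\frac{N^3-N}{6}\operatorname{vol}(M_3),\qquad \operatorname{Re}S_1^{\rm geom}=-\frac{2N^3-N-1}{12\pi}\operatorname{vol}(M_3)+O(1). \tag{2.2}$$

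### 2.2 Octahedral gluing

Let $M_3=\mathbb H^3/\Gamma$ be closed and oriented. A *positive spun triangulation* is an ideal triangulation of the complement of a link $\mathcal K\subset M_3$ on which Thurston's gluing and filling equations have a solution with all shapes in the upper half-plane. The link is then geodesic, and the tetrahedra spiral towards it. Their lifts to $\mathbb H^3$ meet only along common faces, and each ideal vertex is an endpoint of a lift of $\mathcal K$.

Such triangulations exist for all hyperbolic fillings of the figure-eight knot, and for all sufficiently long fillings of any geometrically triangulated cusped manifold [16]. A recent preprint shows that every cusped hyperbolic manifold has a geometric triangulation [17]. Together with the Jørgensen-Thurston theorem, this covers all but finitely many $M_3$ below any given volume.

For a tetrahedron $\Delta$ with positively ordered vertices $v_0,\dots,v_3\in\mathbb C$, write $v_{ij}=v_i-v_j$ and

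$$\zeta=v_{01}v_{23},\qquad \zeta'=v_{03}v_{12},\qquad \zeta''=v_{02}v_{31},\qquad z=-\zeta'/\zeta''.$$

The shapes $z$, $z'=1/(1-z)$ and $z''=1-1/z$ belong to the edge pairs $01|23$, $03|12$ and $02|13$. The choice of the pair called $z$ is a *quad*.

At rank $N$, each tetrahedron contains $(N^3-N)/6$ octahedra [8, 9], which we call *sites*. A site is a pair $x=(s,\Delta)$, where $s$ assigns non-negative integers with sum $N-2$ to the vertices of $\Delta$. Its six corners are the lattice points $t=s+e_i+e_j$, and its centre is $m_x=s+\frac12 1_\Delta$. The corners carry parameters $Z,Z',Z''$ in the same pattern as the edges. With $\hbar=2\pi ib^2$ they obey

$$Z+Z'+Z''=i\pi\kappa,\qquad \sum_{\text{corners at }t}Z^{ij}_x=2\pi i\kappa,\qquad \kappa=1+\frac{\hbar}{2\pi i}. \tag{2.3}$$

For $1\le k<N$, the slice $t_v=N-k$ is the cusp torus with each triangle cut into $k^2$ small ones. Let $U_k$ and $V_k$ be the logarithmic holonomies of the meridian and a longitude in this slice. We suppress the label of the link component.

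The gluing constraints Poisson commute with one another and with these holonomies. Together with the $U_k$ they define a real Lagrangian subspace [9]. At the geometric solution each site has the shape of its tetrahedron, $U_k=2\pi i$, and $V_k=\ell$, the complex length of the link component. With the orientation $\partial S/\partial U=V/2$ for $N=2$, Schläfli's formula gives $\operatorname{Re}\ell>0$.

### 2.3 Expansion around a rescaled saddle

The state integral is the $S^3_b$ partition function of $\mathcal T_N[M_3]$. Dehn filling gauges the $SU(N)$ symmetry of each cusp (see [18] for $N=2$), so

$$\mathcal Z=\int dV\prod_{i<j}4\sinh\frac{V_{ij}}2\sinh\frac{V_{ij}}{2b^2}\int dZ\;e^{\mathcal Q(Z,V,\kappa)/\hbar}\prod_{x\in X}\psi_\hbar(Z_x). \tag{2.4}$$

Here $X$ is the set of sites, $V_{ij}=V_i+\dots+V_{j-1}$, and $\psi_\hbar$ is the quantum dilogarithm,

$$\log\psi_\hbar(Z)\sim\sum_n \frac{B_n\hbar^{n-1}}{n!}\operatorname{Li}_{2-n}(e^{-Z}),\qquad B_1=\tfrac12 .$$

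The Gaussian kernel imposes the gluing constraints and may contain delta functions. Every constant in (2.3) is proportional to $\kappa$, so $\mathcal Q$ is a homogeneous quadratic form in $(Z,V,\kappa)$. The overall phase of (2.4) is conventional and drops out of the index.

The formal expansion [19] of (2.4) at the solution with positive shapes defines $B^{\overline{\rm geom}}$. In this expansion the measure is $\prod_{i<j}e^{i\pi\kappa V_{ij}/\hbar}(1-e^{-V_{ij}})$. Its exponential factor is also homogeneous, and it imposes $U_k=2\pi i\kappa$.

The homogeneity suggests expanding around $\kappa$ times the classical solution:

$$Z_x=\kappa\log z_x+\sqrt\hbar\,\phi_x,\qquad V_{ij}=\kappa(j-i)\ell+\sqrt\hbar\,(j-i)^3\phi_{ij}.$$

We regard the pairs $ij$ as a set $Y$ of extra sites. The factor $(j-i)^3$ is only a convenient normalization. Let $W_k$ be the $k$-th derivative of $\operatorname{Li}_2(e^{-Z})$ at $Z=\log z$, so that $W_2=1/(z-1)=\zeta''/\zeta$. Define

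$$I_x=\log\psi_\hbar(Z_x)-\frac{\kappa^2}{\hbar}W_0-\frac{\kappa}{\sqrt\hbar}W_1\phi_x-\frac12W_2\phi_x^2-\text{const},\qquad I_{ij}=\log\frac{1-e^{-V_{ij}}}{1-e^{-(j-i)\ell}}. \tag{2.5}$$

The constant is independent of $\hbar$ and is chosen so that $I_x=O(\sqrt\hbar)$. The saddle point equations now give

$$\log B^{\overline{\rm geom}}=\frac{\kappa^2}{\hbar}S_0^{\overline{\rm geom}}+\text{const}+F(\hbar),\qquad F=\log\mathbb E\exp\sum_{x\in X\cup Y}I_x(\phi_x), \tag{2.6}$$

where $\mathbb E$ is a normalized Gaussian average. The coefficient of $\hbar$ in $\kappa^2/\hbar$ is $-1/4\pi^2$. Thus (1.3) follows if every Taylor coefficient of $F$ is of order $N$ up to logarithms.

The covariance $G$ on $X$ is given by linear response. We have $\delta Z=GJ$ when $(\delta Z,\delta Z'')$ solves the linearized gluing and meridian equations together with

$$\delta Z''_x-W_2\,\delta Z_x=J_x. \tag{2.7}$$

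This problem has a unique solution. If $J=0$, the symplectic product of a solution with its complex conjugate vanishes, because the Lagrangian is real. This product is proportional to $\sum_x\operatorname{Im}W_2\,|\delta Z_x|^2$, and $\operatorname{Im}W_2<0$ at every site.

### 2.4 Proper graphs

The series $F$ is a sum of connected Feynman graphs, finitely many at each order. Call a graph *proper* if it stays connected after any one edge is deleted. Let $\mathcal P[\chi]$ be the sum of proper graphs with vertices $I_x^{(k)}(\chi_x)$, and let $J_x=\langle I_x'\rangle$ in the interacting theory. Every connected graph is a tree of proper ones, which gives the standard identities

$$J=\nabla\mathcal P[GJ],\qquad F=\mathcal P[GJ]-\tfrac12\,J\cdot GJ. \tag{2.8}$$

We call $T_x=\partial_x\mathcal P[0]$ the *tadpole*. We also write $\mathcal P[0]=\sum_xf_x$, sharing each graph equally among its vertices.

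All estimates below concern a fixed order in $\hbar$. The symbol $\lesssim$ bounds an absolute value up to a constant times a power of $\log N$.

## 3 The lattice propagator

### 3.1 Admissible discs

Consider the sites of the lifted triangulation of $\mathbb H^3$. For $x\ne y$, put $\delta=m_x-m_y$. A round disc $D\subset\mathbb{CP}^1$ is *admissible* for $(x,y)$ if:

- vertices with $\delta_v>0$ lie inside it;
- vertices with $\delta_v<0$ lie outside it;
- common vertices of $\Delta_x$ and $\Delta_y$ with $\delta_v=0$ lie on its boundary.

For a lattice point $t$ and a site $y$, we impose the first two conditions with $\delta=t-m_y$.

In the Klein model a disc is cut out by an affine function, so these conditions are linear. If they had no solution, linear programming duality would give an affine relation among the vertices with positive part in $\Delta_x$ and negative part in $\Delta_y$. Two faces without a common vertex would then intersect, which is impossible.

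The next subsection applies to any collection of sites in which all pairs have admissible discs.

### 3.2 A local formula

For a function $u$ on lattice points, define $\partial u$ at each site by

$$\delta Z=u_{03}+u_{12}-u_{02}-u_{13},\qquad \delta Z''=u_{01}+u_{23}-u_{03}-u_{12},$$

where $u_{ij}=u(s+e_i+e_j)$. This is a combination of the Hamiltonian vectors of the gluing constraints. It therefore preserves the holonomy of every closed curve in a slice [9], including those around lattice points. Meridians lift to closed curves, so $\partial u$ solves all the linearized gluing and meridian equations. Moreover,

$$\zeta\,(\delta Z''-W_2\delta Z)=\zeta(u_{01}+u_{23})+\zeta'(u_{03}+u_{12})+\zeta''(u_{02}+u_{13}). \tag{3.1}$$

For $y=(s',\Delta')$ we set

$$u_y(t)=\frac{\zeta_y}{4\pi^2}\int_D\;\prod_v\Big(\frac{\xi-v}{\eta-v}\Big)^{t_v-s'_v}\frac{d\xi\wedge d\eta}{\prod_{v\in\Delta'}(\xi-v)}. \tag{3.2}$$

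Here $D$ is admissible for $(t,y)$, and $\eta$ is the reflection of $\xi$ in $\partial D$. The expression is Möbius invariant.

The integrand is $\alpha(\xi)\wedge\beta(\eta)$, where $\alpha$ is holomorphic inside $D$ and $\beta$ is holomorphic outside. By Stokes' theorem the integral equals $\oint_{\partial D}(\int\alpha)\beta$. It is therefore holomorphic in the vertices. It is also independent of $D$, since the admissible affine functions form a convex set.

We claim that $\partial u_y$ solves (2.7) with a unit source at $y$.

**Away from the source.** For $x\ne y$, a disc admissible for $(x,y)$ can be used at all six corners of $x$. Indeed, at most three relevant vertices lie on its boundary, and they can be pushed independently to whichever side a given corner requires. The integrand has at most a simple pole at each of them, so the limit exists by dominated convergence.

Now put $\theta_v=(\xi-v)/(\eta-v)$. Then

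$$\theta_0\theta_3+\theta_1\theta_2-\theta_0\theta_2-\theta_1\theta_3=-\,\zeta\,\frac{(\xi-\eta)^2}{\prod_{v\in\Delta_x}(\eta-v)},$$

and the same holds for the other two quads. Hence $\delta Z''/\delta Z=\zeta''/\zeta$, and (3.1) vanishes.

**At the source.** Taking residues gives $u_y(s'+e_0+e_1)=\log z/2\pi i$. The other corners follow by symmetry, and the right side of (3.1) becomes

$$\frac{\zeta_y}{2\pi i}\cdot2(\log z+\log z'+\log z'')=\zeta_y,$$

as required.

The resulting propagator, for $x\ne y$, is

$$G^0(x,y)=-\frac{\zeta_x\zeta_y}{4\pi^2}\int_D(\xi-\eta)^2\prod_v\frac{(\xi-v)^{\delta_v-n_v}}{(\eta-v)^{\delta_v+n_v}}\;d\xi\wedge d\eta,\qquad n=\tfrac12(1_{\Delta_x}+1_{\Delta_y}). \tag{3.3}$$

Exchanging $\xi$ and $\eta$ shows that it is even in $\delta$, and hence symmetric. On the diagonal,

$$G^0(x,x)=-\frac{z-1}{\pi i}\Big(\frac{\log z'}{z}+\log z''\Big). \tag{3.4}$$

**Example: the one-loop tadpole.** From (2.5),

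$$I_x=\sqrt\hbar\,\Big[\frac{W_3}6\phi^3-\frac{\log z'+z\log z''}{2\pi i\,(z-1)}\,\phi\Big]+O(\hbar),\qquad W_3=-\frac{z}{(z-1)^2}.$$

The self-contraction $\frac12W_3G^0(x,x)$ cancels the linear term exactly. Section 4 extends this cancellation to all orders.

### 3.3 Decay and images

Let $d(x,y)=\sum_v|s_v-s'_v|$, and take $D$ to be the unit disc. Each vertex off the circle contributes to (3.3) a bounded function times a Blaschke factor raised to a power at least $|s_v-s'_v|-1$. Each vertex on the circle contributes $|\xi-v|^{-2}$. With $\varepsilon=1-|\xi|$, the integrand is thus bounded by

$$C\,\varepsilon^2e^{-c\,d\,\varepsilon}\prod_{v\in\partial D}|\xi-v|^{-2}.$$

A vertex on the circle costs one power of $\varepsilon$ in the angular integral. We obtain

$$|G^0(x,y)|\le C\begin{cases}(1+d)^{-2}&\text{if }s_v=s'_v\text{ at a common vertex},\\ (1+d)^{-3}&\text{otherwise}.\end{cases} \tag{3.5}$$

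For a fixed finite set of vertices only finitely many discs are needed. The constant is then independent of the sites and locally uniform in the vertex positions.

On $M_3$, appendix A shows that

$$G(x,y)=\sum_{\tilde y}G^0(\tilde x,\tilde y)+O(N^{-3}\log N). \tag{3.6}$$

The sum runs over lifts of $y$ whose tetrahedron shares a vertex with that of a fixed lift $\tilde x$. Each term obeys (3.5), and the constants $C$ have a finite sum independent of $N$.

## 4 Cancellations on infinite lattices

### 4.1 Stepped lattices

Take a convex ideal bipyramid with apexes $v_0,v_4$. The affine relation among its five vertices has signs $\epsilon=(+,-,-,-,+)$. We now allow sites $(s,\hat\imath)$ with any $s\in\mathbb Z^5$ of sum $N-2$, where $\hat\imath$ is the tetrahedron omitting $v_i$. The value of $N$ is immaterial here, since it can be changed by a translation.

Such a site is the common facet of the unit 5-cubes based at $s$ and $s-e_i$. We view it as a bond between them. Order the cubes with coordinate sum $N-2$ or $N-3$ by

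$$c\preceq c'\quad\Longleftrightarrow\quad\epsilon_i(c_i'-c_i)\ge0\ \text{ for all }i.$$

A *cut* is the set of bonds leaving a downward closed set of cubes, called an ideal. Each site of a cut carries an arbitrary quad.

Two examples matter. An ideal bounded by a coordinate hyperplane gives the *flat lattice* of one tetrahedron. The ideal $\{c_0<0\text{ or }c_4<0\}$ gives the *wedge*, which consists of two flat half-spaces glued along the face $v_1v_2v_3$.

Any two sites of a cut have an admissible disc. The sign conditions can fail only if all $\epsilon_i\delta_i$ have the same weak sign and all five vertices are constrained. In that case the upper end of one bond would precede or equal the lower end of the other, which is impossible in a cut.

For the same reason, a line in the direction $(3,-2,-2,-2,3)$ contains at most one site of each type from a given cut. A ball of radius $R$ therefore contains $O(R^3)$ sites. Using a direction with $v$-component zero and the other signs equal to $\epsilon$, we find that $O(R^2)$ of these lie in a given plane $s_v=\text{const}$. By (3.5), the row sums of $|G^0|$ up to distance $R$ are $O(\log R)$.

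Now fix one vertex of a proper graph, and suppose that its longest edge has length between $R$ and $2R$. That edge is $O(R^{-2})$. The graph stays connected without it, so we can sum the positions along a spanning tree at the cost of logarithms. Summing over dyadic scales gives, uniformly over cuts,

$$\text{configurations reaching distance }R\text{ contribute }O(R^{-2}\log^pR). \tag{4.1}$$

In particular, $T_x$ and $f_x$ converge on every cut. On the flat lattice with a uniform quad they are holomorphic functions $T(z)$ and $f(z)$ on the upper half-plane.

### 4.2 Local moves

Adding one cube to an ideal, or removing one, exchanges two sites for three by a 2-3 move. Changing the quad at one site is a second kind of move.

Let a move replace the sites $A$ by $A'$, and let $\Sigma$ be a finite set of sites common to the two cuts. Let $\dot Z_a$ be the variation of $\log z_a$ under any infinitesimal displacement of the five vertices. For every polynomial $\mathcal O$ in the fields on $\Sigma$,

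$$\mathbb E\Big[\mathcal O\prod_{a\in A}e^{I_a(\phi_a+\dot Z_a)}\Big]=\mathbb E\Big[\mathcal O\prod_{a\in A'}e^{I_a(\phi_a+\dot Z_a)}\Big], \tag{4.2}$$

with covariance $G^0$ on both sides. We derive this from the pentagon and Fourier identities in appendix B.

We also need a rigidity statement.

*A holomorphic one-form on the upper half-plane vanishes if it is invariant under change of quad and its sums over the two triangulations of every convex bipyramid agree.*

To prove it, put one vertex at infinity and evaluate the form on a displacement of that vertex, in the coordinate $1/v$. This gives a holomorphic function $\Omega(v_1,v_2,v_3)$ of a positive triangle. It is cyclically symmetric, translation invariant and homogeneous of degree one. The 2-3 relation reads

$$\Omega(v_1,v_2,v_3)=\Omega(v_4,v_2,v_3)+\Omega(v_1,v_4,v_3)+\Omega(v_1,v_2,v_4) \tag{4.3}$$

for $v_4$ inside the triangle.

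It follows that $\partial_1\partial_2\partial_3\Omega=0$, so $\partial_1\partial_2\Omega=\gamma/(v_2-v_1)$ and cyclically. Integrating gives $\partial_i\Omega=\gamma Z_i+\gamma'$, where $Z_i$ is the logarithmic shape at the corner $v_i$. Translation invariance requires $i\pi\gamma+3\gamma'=0$. Differentiating (4.3) in $v_4$ requires $2\pi i\gamma+3\gamma'=0$. Thus $\Omega$ is constant, and it vanishes by homogeneity.

### 4.3 Vanishing of tadpoles

We show by induction that $T_x=0$ on every cut. Suppose that all tadpoles are $O(\hbar^\nu)$, and let $\tau_x$ be the coefficient of $\hbar^\nu$. The hypothesis holds for $\nu=\frac12$.

**One move.** Let $\Sigma$ consist of the common sites within distance $R$ of the move. Let $T^R_y$ be the tadpoles of the finite system $A\cup\Sigma$. In both $A\cup\Sigma$ and $A'\cup\Sigma$, replace $I_y$ by $I_y-T^R_y\phi_y$ for $y\in\Sigma$. Identity (4.2) still applies.

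In the first system the tadpoles on $\Sigma$ now vanish. In the second they are sums of graphs meeting $A'$, minus sums of graphs meeting $A$. So in both systems every remaining tadpole comes from graphs that meet the move. By (4.1), these tadpoles are within $O(R^{-1})$ in $\ell^1$ norm of their infinite-volume values.

Solving (2.8) order by order multiplies this error only by powers of $\log R$. As $R\to\infty$, the coefficient of $\hbar^\nu$ in $J$ therefore tends to the following limits, with primes denoting the second cut:

- $\tau_a$ on $A$ and $0$ on $\Sigma$ in the first system;
- $\tau'_a$ on $A'$ and $\tau'_y-\tau_y$ on $\Sigma$ in the second.

By (4.2), the two values of $J_y$ agree for $y\in\Sigma$. The term linear in $\dot Z$ gives $\sum_AJ_a\dot Z_a=\sum_{A'}J'_a\dot Z_a$. Hence

$$\tau'_y=\tau_y\quad(y\text{ common}),\qquad \sum_A\tau_a\dot Z_a=\sum_{A'}\tau'_a\dot Z_a. \tag{4.4}$$

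**Independence of the cut.** Take two cuts containing $x$, with the same quad at $x$. Modify both outside the finite set of cubes $\{c_i\ge-R\text{ for all }i\}$, so that there they agree with the ideal $\{c_0<-R\text{ or }c_4<-R\}$. The results are again ideals.

They are connected through their intersection by finitely many moves, none of which involves $x$. By (4.4) they have the same $\tau_x$. Sending $R\to\infty$ and using (4.1) shows that the original cuts do too.

Thus $\tau_x$ equals its flat value $\tau(z_x)$. The second relation in (4.4) says that $\tau(z)\,d\log z$ satisfies the hypotheses of the rigidity statement. So $\tau=0$, which completes the induction.

### 4.4 Vanishing of the vacuum energy

Repeat the argument for one move, now with $T=0$. At every order, $J$ tends to zero in $\ell^1$ norm as a power of $R$. By (2.8), $F-\mathcal P[0]\to0$ in both systems. Identity (4.2) then shows that *the sum of proper vacuum graphs meeting $A$ equals the sum of those meeting $A'$*. The same holds for any finite sequence of moves.

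**Bulk.** Add to the wedge ideal all cubes with $c\ge0$, at $N=R$. This replaces two tetrahedra of $(R^3-R)/6$ sites each by three. By (4.1), boundary effects are $O(R^2)$. The terms of order $R^3$ show that $\sum f(z)$ is the same for both triangulations of the bipyramid.

Changing all quads in one large tetrahedron shows likewise that $f(z)=f(z')$. By rigidity, $df=0$. The 2-3 relation then gives $2f=3f$, so $f=0$.

**Faces.** Let $\sigma$ be the sum of $f_x$ over the wedge, modulo translations along the face. Since $f=0$, (4.1) bounds the term at depth $j$ by $O(j^{-2}\log^pj)$, so the sum converges.

Add to the wedge ideal the cubes with $c\ge0$ and $c_0,c_4<w$, again at $N=R$. Over a triangle of area $R^2/2+O(R)$, the single fold of the wedge becomes a staircase with three folds, at $(c_0,c_4)=(w,0)$, $(w,w)$ and $(0,w)$. Taking $R\to\infty$ shows that the energy per unit area is unchanged.

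The outer two folds are translates of the wedge. The middle one is its image under $t\to-t$, which preserves $G^0$ because (3.3) is even in $\delta$. Taking $w\to\infty$ and using (4.1) gives $\sigma=3\sigma$, so $\sigma=0$.

Finally, the wedge makes sense for any two tetrahedra on opposite sides of a face, whether or not their union is convex. The discs exist by section 3.1. Both $T_x$ and $\sigma$ are holomorphic in the two apexes, which range over a connected domain. They vanish on the open set of convex configurations, and therefore

$$T_x=0,\qquad\sigma=0\qquad\text{on every wedge}. \tag{4.5}$$

## 5 Large $N$ limit of the index

### 5.1 Weighted bounds

We return to $M_3$. For $x\in X$, let $s_{(3)}$ be its third largest coordinate, which measures its distance from the edges of the triangulation. Define

$$\mu(x)=\frac1{1+s_{(3)}},\qquad \mu(ij)=\frac1{j-i},\qquad\text{so that}\quad\sum_{X\cup Y}\mu^2\lesssim N. \tag{5.1}$$

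Since $\operatorname{Re}\ell>0$, the coefficients of $I_{ij}$ decay exponentially in $j-i$ and are $O(\mu(ij)^2)$.

We claim that the covariance on $X\cup Y$ is bounded entrywise by a symmetric matrix $K$ with

$$K\mu\lesssim\mu. \tag{5.2}$$

**Lattice sites.** Let $r(x,y)$ be the $\ell^1$ distance between the sorted coordinate vectors. It is at most $d(\tilde x,\tilde y)$ for any lifts. By (3.6), $G\lesssim(1+r)^{-3}$, except that $G\lesssim(1+r)^{-2}$ when a coordinate of $x$ equals one of $y$. In particular $\sum_y|G(x,y)|\lesssim1$.

For $r\le1/(2\mu(x))$ we have $\mu(y)\le2\mu(x)$. For larger radii $R$, note that $\mu\le\sum_{w\ne v}(1+s_w)^{-1}$ for any vertex $v$. The sum of $\mu$ over a disc of radius $R$ in a plane $s_v=\text{const}$ is therefore $\lesssim R$, and its sum over a ball is $\lesssim R^2$. Each dyadic shell contributes $\lesssim1/R$. This proves $|G|\mu\lesssim\mu$.

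**Holonomies.** Average $V_k$ over a fixed annulus of parallel longitudes. A given small triangle meets a fraction $O(1/k)$ of them. Thus $\delta V_k$ is a linear form in $(\delta Z,\delta Z'')$ with coefficients bounded by $a_k(x)=C/k$ on the sites adjacent to the slice, and by $a_k(x)=0$ elsewhere.

A site is adjacent to boundedly many slices, all with $k\ge1/\mu(x)$. Together with the planar bound above, this gives

$$\sum_ka_k(x)\lesssim\mu(x),\qquad\sum_xa_k(x)\mu(x)\lesssim1.$$

So the matrix $\mathsf a_{ij,x}=(j-i)^{-3}\sum_{k=i}^{j-1}a_k(x)$ obeys $\mathsf a\mu\lesssim\mu$ and $\mathsf a^T\mu\lesssim\mu$.

A source for $\phi_{ij}$ translates the Lagrangian along the Hamiltonian vector of $\phi_{ij}$, whose components are also bounded by $\mathsf a$. Subtracting that vector reduces the response problem to (2.7). We may therefore take $K=C\,E(1+|G|)E^T$ with $E=\binom{1}{\mathsf a}$, which proves (5.2).

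**Graphs.** Fix one vertex of a proper graph at $x$, and put $K$ on every edge. Then

$$\text{the position sum is }\lesssim1,\quad\text{and it is }\lesssim\mu(x)\text{ if some vertex carries a factor }\mu. \tag{5.3}$$

Related bounds appear in [20]. To prove (5.3), note that (5.2) and symmetry give $K^j(y,y')\lesssim1$ for each fixed $j$. A proper graph can be built from its root by successively attaching paths at both ends. Remove these paths in reverse order.

Summing over the interior of a path gives $K^j\lesssim1$. If an interior vertex carries $\mu$, the sum is instead

$$\sum_wK^i(y,w)\,\mu(w)\,K^j(w,y')\lesssim\mu(y).$$

The factor $\mu$ thus moves to an endpoint, and eventually to the root.

### 5.2 All loop orders

Fix $x\in X$ and put $R=1/\mu(x)$. In the lifted lattice, the ball of radius $R/10$ about $x$ agrees with a ball in the wedge of the nearest face.

Distinct lifts of any site $y$ are at distance at least $s_{(3)}(y)$. This is clear if their tetrahedra share at most two vertices. If they share a face, the two omitted vertices have different labels, because no nontrivial element of $\Gamma$ stabilizes a face.

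Consider a proper graph rooted at $x$ with all vertices in $X$, and measure edge lengths by the nearest lift. Suppose some edge is longer than a small fixed multiple of $R$. That edge is $\lesssim R^{-2}$ by (3.6), and the rest of the graph can be summed along a spanning tree. If there is no such edge, the configuration lifts uniquely to the ball, where $G-G^0\lesssim R^{-2}$.

Using (4.1) for the wedge, we conclude that these graphs reproduce the wedge values of $T_x$ and $f_x$ up to errors $\lesssim\mu(x)^2$.

The wedge tadpole vanishes by (4.5). Graphs with a vertex in $Y$ carry a factor $\mu$, so (5.3) gives $T\lesssim\mu$ on all of $X\cup Y$. Solving (2.8) order by order with (5.2) and (5.3) then yields

$$J\lesssim\mu,\qquad \chi=GJ\lesssim\mu,$$

where $G$ now denotes the full covariance.

Next we compare $F$ with $\mathcal P[0]$. By (2.8), their difference consists of $T\cdot\chi$, the term $-\frac12J\cdot\chi$, and proper graphs with at least two insertions of $\chi$. Root each such graph at one insertion and apply (5.3) to another. This gives

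$$F-\mathcal P[0]\lesssim\sum\mu^2\lesssim N.$$

It remains to bound $\mathcal P[0]$. Graphs meeting $Y$ can be rooted there, and they contribute $\lesssim\sum_Y\mu^2\lesssim N$. In the remaining graphs, replacing $f_x$ by its wedge value costs $\lesssim\sum_X\mu^2\lesssim N$.

On each side of a face, the number of sites at depth $j$ for which that face is nearest is $N^2/2+O(N(1+j))$. The wedge density at that depth is $O((1+j)^{-2})$ up to logarithms. Hence

$$\mathcal P[0]-\frac{N^2}{2}\sum_{\rm faces}\sigma\;\lesssim\;N.$$

Every $\sigma$ vanishes by (4.5). We have shown that $F\lesssim N$ at each order, which proves (1.3).

### 5.3 The entropy function

Insert (1.3) and (2.2) into (2.1). The result is

$$\log\mathcal I_{\rm sci}\;\sim\;\frac{i\,(N^3-N)\operatorname{vol}(M_3)}{12\pi^2}\,\frac{(\omega+2\pi i)^2}{\omega}+\sum_{k\ge0}R_k(N)\,\omega^k,\qquad R_k(N)\lesssim N. \tag{5.4}$$

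The holographic dictionary is $L^2/G_{(4)}=2N^3\operatorname{vol}(M_3)/3\pi^2$ [4]. With it, the $N^3$ term of (5.4) is exactly the entropy function (1.1). No coefficient in the $\omega$ expansion has a correction of order $N^\gamma$ with $1<\gamma<3$.

The numerator $(\omega+2\pi i)^2$ comes from the factor $\kappa^2$ in (2.6). As a check, the constant term of $\kappa^2S_0/\hbar$ reproduces the $N^3$ coefficient of the analytic torsion in (2.2), which was not used in sections 3 and 4.

The same estimate applies to the squashed sphere. The geometric saddle of (2.4) has free energy

$$-\operatorname{Re}\log B^{\overline{\rm geom}}=\frac{N^3-N}{12\pi}\,(b+b^{-1})^2\operatorname{vol}(M_3),$$

up to terms $\lesssim N$ at each order in $b^2$.

## 6 Conclusions

We have proved the large $N$ conjecture (1.2) for the state-integral invariants of closed hyperbolic manifolds with a positive spun triangulation. For these manifolds, the match of [4] between the index and the rotating black hole no longer requires an assumption about higher loops. The mechanism is local. Once the saddle is rescaled by $1+b^2$, the pentagon identity forces the tadpoles, the bulk energy and the face energy to vanish at every order.

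### 6.1 Future directions

**Terms of order $N$.** Our remainder comes from the edges of the triangulation, the images and the Dehn filling measure. The predictions of [7] require these contributions to cancel at order $N$ beyond one loop. We have not shown this, nor have we shown that the $\log N$ term of [4] is independent of $\omega$.

**Finite $\omega$.** The estimates are not uniform in the loop order. Taking $N\to\infty$ at fixed $\omega$ would need a non-perturbative version of section 4, together with control of the other flat connections.

**Other triangulations.** Positivity of the shapes is used to invert the kinetic operator and to find admissible discs. Allowing flat or negatively oriented tetrahedra would require a replacement for both steps.

## A The sum over images

We prove (3.6). Let $\Delta$ and $\Delta'$ be lifted tetrahedra containing $x$ and $y$.

**A common vertex.** Put the common vertex at $\infty$, and put the other end of its lift of $\mathcal K$ at $0$. The tetrahedra at this vertex avoid the axis and form finitely many orbits under a map $\xi\to\lambda\xi$ with $|\lambda|>1$.

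After rescaling, and exchanging the two tetrahedra if needed, $\Delta'$ belongs to a finite list. The finite vertices of $\Delta$ then lie within $O(|\lambda|^{-k})$ of $0$, where $k$ counts the steps between the two along the axis.

The axis and $\Delta'$ meet only at $\infty$. We can therefore choose discs separating $0$ from the finite vertices of $\Delta'$, with $\infty$ inside, outside or on the boundary. These three discs are admissible for all large $k$, while $\zeta_x=O(|\lambda|^{-k})$. Thus (3.5) holds with $C=O(|\lambda|^{-k})$, which is summable.

**No common vertex.** Such tetrahedra lie at a distance $\varrho\ge\varrho_0>0$. Indeed, all tetrahedra entering a thin tube around one lift of $\mathcal K$ share a vertex, and outside these tubes the triangulation is locally finite and cocompact.

Centre their common perpendicular on the unit hemisphere. The vertices $v$ of $\Delta$, and the inverses $w$ of the vertices of $\Delta'$, then have modulus at most $e^{-\varrho/2}$. Computing $\zeta_y$ from the $w$'s, formula (3.3) becomes

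$$G^0=\frac{\zeta_x\zeta_y}{2\pi^2i}\int_{|\xi|<1}(1-|\xi|^2)^2\prod_v\frac{(\xi-v)^{s_v}}{(1-v\bar\xi)^{s_v+1}}\prod_w\frac{(\bar\xi-w)^{s'_w}}{(1-w\xi)^{s'_w+1}}\;d^2\xi .$$

The integral is holomorphic in $(v,w)$, and it is $O(N^{-3})$ uniformly for $|v|,|w|\le e^{-\varrho_0/2}$. It is even under $(v,w)\to(-v,-w)$. Its value at the origin is $2\pi/(N^3-N)$, independently of $s$ and $s'$. By the Schwarz lemma, it differs from this value by $O(e^{-\varrho}N^{-3})$.

Let $h$ and $h'$ be the distances from the ends of the perpendicular to the centres of the two tetrahedra. Three vertices of $\Delta$ lie within $O(e^{-\varrho/2-h})$ of one another, so $\zeta_x=O(e^{-\varrho-h})$. The same holds for $\zeta_y$ with $h'$. Therefore $G^0(x,y)$ differs from its average over $y\in\Delta'$ by

$$O\big(N^{-3}e^{-3\varrho-h-h'}\big). \tag{A.1}$$

For fixed $\Delta$, we count the $\Delta'$ with $\varrho,h,h'$ in given unit intervals. The far end of the perpendicular lies in one of $O(e^{2\varrho})$ unit balls. The centre of $\Delta'$ is within distance $h'+O(1)$ of that ball, and within bounded distance of a lift of $\mathcal K$ passing near it. This leaves $O((1+h')e^{2\varrho})$ possibilities, so (A.1) sums to $O(N^{-3})$.

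**Summation.** Split a unit source at $y$ into its average over the tetrahedron and a part with zero average. The response to the average is constant on each tetrahedron and is given by the $N=2$ problem. It is therefore $O(N^{-3})$.

For the part with zero average, the sum over images converges absolutely by the two estimates above. Each term solves the linearized gluing and meridian equations, so the sum does too. It is $\Gamma$-invariant and satisfies (2.7), so by uniqueness it is the response on $M_3$.

For tetrahedra sharing a vertex, the subtracted averages total $O(N^{-3}\log N)$ by (3.5). This proves (3.6).

## B The identity for local moves

We use two published identities for the quantum dilogarithm [21], whose formal Gaussian versions are proved in [22].

- **Fourier identity.** The state $\psi_\hbar$ is invariant under the affine symplectic map that cyclically permutes $(Z,Z',Z'')$.
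- **Pentagon identity.** Three copies of $\psi_\hbar$, reduced along the constraint $\sum Z^{04}=2\pi i\kappa$, equal two copies. The identification matches the sums of parameters at each outer edge of the bipyramid.

Both hold up to a constant of the form $\exp(\gamma\kappa^2/\hbar+\gamma')$, because the constants involve $b$ only through an exponential of $b^2+b^{-2}$.

On a finite set of sites, the covariance $G^0$ amounts to pairing these states with the Gaussian state of a complex Lagrangian. That Lagrangian is spanned by the vectors $\partial u_y$. It does not depend on the quads, since $u_y/\zeta_y$ does not. For a 2-3 move, we must check that the Lagrangian on the three-site side is the preimage of the one on the two-site side.

Let $c$ be the cube being added or removed. Its ten lattice points with sum $N$ correspond to the ten edges of the bipyramid. Let $t^*$ correspond to the inner edge $04$. For any $u$, the restriction of $\partial u$ to the three sites satisfies the linearized edge constraint and reduces to its restriction to the two sites. A function supported at $t^*$ gives the direction of the reduction.

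Let $t\ne t^*$ be a corner of a site in $A\cup A'\cup\Sigma$. A disc with the sign pattern of $t-c-\frac12(1,1,1,1,1)$ is admissible for all five sites of the move. Such a disc exists unless the pattern is $\pm\epsilon$.

Among the ten points, that pattern occurs only at $t^*$. For a corner of $y\in\Sigma$, it would place both ends of the bond $y$ weakly above $c$, or both weakly below. Either case contradicts $y$ belonging to both cuts.

With this common disc, the five integrands (3.2) are a common factor times $\xi-v_i$ when $c$ has sum $N-2$, and times $\eta-v_i$ when it has sum $N-3$. Away from $t^*$, the three functions $u_a$ therefore span the same two-dimensional space as the other two.

The resulting linear combination of the three that vanishes away from $t^*$ is nonzero at $t^*$, because the vectors $\partial u_a$ are independent. The functions $u_y$ with $y\in\Sigma$ are common to both sides. This proves that the Lagrangians correspond.

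Now expand the two identities around $\kappa\log z$. All affine shifts are proportional to $\kappa$, so recentering changes only $\gamma$. After we remove the factors subtracted in (2.5), we obtain (4.2) at $\dot Z=0$, up to a factor $\exp(\gamma\kappa^2/\hbar+\gamma')$. For $\mathcal O=1$ both sides are $1+O(\hbar)$, so this factor equals one.

Finally, translate each state by $\sqrt\hbar\,(\dot Z_a,W_2\dot Z_a)$. This vector is tangent to the family of bipyramids, so the translation commutes with the reduction. It leaves the Gaussian $e^{W_2\phi_a^2/2}$ invariant and shifts the argument of $I_a$ by $\dot Z_a$. This gives (4.2) in general.
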